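\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand*\R{\mathbb{R}}
\newcommand*\F{\mathbb{F}}
\newcommand*\E{\mathbb{E}}
\newcommand*\Dir{\mathcal{E}}
\newcommand*\one{\mathbf 1}
\newcommand*\norm[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\LS}{LS}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\begin{document}

\title{Local Spectral Expansion Implies Hypercontractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral expansion of the links of a simplicial complex controls the spectral gap of its high order random walks. The finer tools of Boolean analysis, namely hypercontractivity and theorems of Kahn--Kalai--Linial (KKL) type, have so far been derived from it with dimension-free bounds only when the eigenvalues of the links are exponentially small in the dimension.

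In this work we show that {\em the local criterion for the spectral gap already yields these tools}. We introduce a {\em log-Sobolev inequality up to pinning} and prove it for every complex with connected links. Its constant is, up to an absolute factor, the one in the local-to-global bound of Alev and Lau on the spectral gap.

As a consequence, suppose that the links are one-sided $\lambda$-expanders with $\lambda=O(1/k)$, and consider the faces with $k$ vertices. Then a set which the walk leaves with probability $K/k$ is mostly covered by links of $O(K)$ vertices in which its density is $e^{-O(K)}$. We also obtain global hypercontractivity, and a KKL theorem for levels up to half of the top one. The range $\lambda=O(1/k)$ is {\em optimal}.

When the marginals are at least $b$, our inequality is an ordinary log-Sobolev inequality, at the price of a factor $\log(1/b)$. This removes $b$ from the exponent in the entropy factorization theorem for spectrally independent distributions.

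The results apply to all matroids, and to the explicit bounded degree Ramanujan complexes whose thickness is at least quadratic in their dimension.
\end{abstract}

\section{Introduction}
The spectral gap of a graph gives one lower bound on the expansion of all of its sets. Many applications need more: small sets should expand much better than large ones, unless they have an evident structure. On the Boolean cube such statements come from the log-Sobolev inequality, or equivalently from hypercontractivity~\cite{Gro75}. They include the KKL theorem~\cite{KKL88}, and they underlie the theory of sharp thresholds~\cite{Fri99} and much of hardness of approximation. This paper studies them on high dimensional expanders.

\paragraph{On high order random walks.} Kaufman and Mass~\cite{KM17} introduced random walks on the faces of a simplicial complex, with the aim of using complexes where expander graphs fall short. They proved that expansion of the links forces every set of faces to expand, a property they called colorful expansion. After the works of Dinur and Kaufman~\cite{DK17}, Kaufman and Oppenheim~\cite{KO20} and Alev and Lau~\cite{AL20}, the spectral gap is well understood. If the links have second eigenvalue $\lambda=O(1/k)$, then the walk on faces with $k$ vertices has gap $\Omega(1/k)$, as it has for $k$ independent coordinates.

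\paragraph{On small sets.} In these walks some small sets expand poorly. For instance, the walk leaves the set of faces through a fixed vertex with probability at most $1/k$. One hopes that such sets are the only obstruction. In product spaces this is a theorem of Bourgain~\cite{Fri99}, whose sharp form for small sets is due to Keevash, Lifshitz, Long and Minzer~\cite{KLLM24}. Bafna, Hopkins, Kaufman and Lovett~\cite{BHKL22} and Gur, Lifshitz and Liu~\cite{GLL22} extended it to high dimensional expanders, but they need $\lambda$ to be at most exponentially small in $k$. This leaves the following problem open.

\paragraph{Question.} {\em Does the local expansion which gives an optimal spectral gap also give hypercontractivity and KKL-type theorems?}
\bigskip

We answer it positively. One-sided expansion with $\lambda=O(1/k)$ gives bounds which do not depend on the dimension, the degree or the size of the complex, and no larger order of $\lambda$ does.

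\paragraph{Exponential versus linear.} Exponentially small eigenvalues allow one to treat a complex as a perturbed product space and to imitate Fourier analysis on it. Many important complexes are far from this regime. Among them are Ramanujan complexes of moderate thickness and the complexes which arise in approximate sampling. Our proof makes no comparison with a product space, and it is short even for product spaces.

\subsection{Spectral gap and log-Sobolev inequalities}
Consider a reversible Markov chain with Dirichlet form $\Dir$. A spectral gap is an inequality $\Var g\le \kappa\Dir(g)$. A log-Sobolev inequality is the stronger statement
$$\Ent(g^2)=\E\left[g^2\log\frac{g^2}{\E g^2}\right]\le\kappa\,\Dir(g).$$
(All logarithms are natural.) For the indicator of a set of measure $\alpha$, it improves the expansion by a factor $\log(1/\alpha)$. Hence it cannot hold with a fixed $\kappa$ on a growing family of bounded degree complexes. We will see that it becomes true once the mean $\E g^2$ is replaced by a discounted maximum of the means of $g^2$ over links.

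\subsection{High dimensional simplicial complexes}
Throughout, $X$ is a finite pure simplicial complex. Its maximal faces have $n$ vertices and carry positive weights which sum to $1$. We count vertices rather than dimensions: {\em level} $k$, denoted $X[k]$, is the set of faces with $k$ vertices.

Choose a maximal face according to the weights, list its vertices in a uniformly random order $v_1,\dots,v_n$, and put $P_k=\{v_1,\dots,v_k\}$. Expectations, norms and the measure $\mu$ on $X[k]$ refer to the law of $P_k$, and $\norm{\cdot}$ is the $L^2$ norm. For $f:X[k]\to\R$ and a face $T$ with $\ell\le k$ vertices we write
$$f_\ell(T)=\E[f\mid T]=\E[f(P_k)\mid P_\ell=T].$$
By symmetry, this is the mean of $f$ over the faces which contain $T$. We call this conditioning {\em pinning} $T$, and we write $\mu(A\mid T)=\E[\one_A\mid T]$.

The {\em link} $X_S$ consists of the sets $x\setminus S$ for $S\subseteq x\in X$, with the conditional weights. For $|S|=j\le n-2$, the {\em graph of $S$} is the weighted graph whose random edge is $(v_{j+1},v_{j+2})$ conditioned on $P_j=S$. Let $\lambda_j$ be the least nonnegative number which bounds from above the second largest eigenvalue of the random walk on each of these graphs. If $\lambda_j\le\lambda$ for all $j$, then $X$ is a (one-sided) {\em $\lambda$-local spectral expander}.

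The {\em down-up walk} on $X[k]$ deletes a uniformly random vertex and resamples it given the other $k-1$. We normalize its Dirichlet form as
$$\Dir_k(f)=k\,\E\Var\big(f(P_k)\mid P_{k-1}\big)=k\big(\norm f^2-\norm{f_{k-1}}^2\big),\qquad \Dir_0=0.$$
Thus $\Dir_k(\one_A)=K\mu(A)$ means that the walk, started at a random face of $A$, leaves $A$ with probability $K/k$. The theorem of Alev and Lau~\cite{AL20} reads
\begin{equation}\label{eq:AL}
\Var f\le\Pi_k\,\Dir_k(f),\qquad\text{where}\qquad \Pi_k=\prod_{j=0}^{k-2}\frac1{1-\lambda_j}.
\end{equation}
Note that $\Pi_k=O(1)$ when $\lambda=O(1/k)$ and $\lambda$ is bounded away from $1$.

\begin{exm}
A distribution on $\Omega^n$ is a complex whose maximal faces are $\{(1,x_1),\dots,(n,x_n)\}$. The down-up walk on the top level is the Glauber dynamics. For a product distribution all the $\lambda_j$ vanish and $\Dir_n(f)$ is the total influence of $f$.
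\end{exm}

\subsection{Our contribution}
We prove one functional inequality, and derive from it both the structure of non-expanding sets and bounds on mixing.

\subsubsection{Log-Sobolev up to pinning}
\begin{dfn}[Pinned mean]
For $Z:X[k]\to[0,\infty)$ and $r\ge e$, the {\em pinned mean} of $Z$ is
$$M_r(Z)=\max_{T\in X,\ |T|\le k} r^{-|T|}\,\E[Z\mid T].$$
The {\em cost} of a non-empty set $A\subseteq X[k]$ is
$$\cost(A)=\log\frac1{M_e(\one_A)}=\min_T\left(|T|+\log\frac1{\mu(A\mid T)}\right).$$
\end{dfn}

A set has small cost if it becomes dense after pinning a few vertices. Our main result is as follows.

\begin{thm}[Log-Sobolev up to pinning, informal version of Theorem~\ref{thm:main}]\label{thm:main-informal}
In every complex with connected links, every $g:X[k]\to\R$ satisfies
$$\E\left[g^2\log\frac{g^2}{M_r(g^2)}\right]\le O(\Pi_k\log r)\cdot\Dir_k(g).$$
\end{thm}

There is no assumption on negative eigenvalues, partiteness, degrees or marginals.

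\paragraph{Informal overview of the proof of Theorem~\ref{thm:main-informal}.} The proof has three steps:
\begin{enumerate}
\item Split the mass $g^2$ into a part which ``forgets'' a vertex and a part which ``pins'' it.
\item Iterate the split to prove the inequality on the low levels of the complex.
\item ``Climb up'' from there to level $k$.
\end{enumerate}

The classical approach removes one vertex at a time, replacing $g$ by the conditional root mean square of $g$. The entropy lost in such a step is comparable to the Dirichlet form as long as $g$ has no tall and narrow spikes. In a sparse complex spikes cannot be avoided. So for every face $y$ one level down we choose a height $h(y)$, and we move the excess $(g(y\cup v)-h(y))_+$ to the link of $v$. The height is chosen so that no $L^2$ mass is lost. Both the entropy lost and the mass moved to links are then bounded by the Dirichlet form.

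The main point is that this nonlinear operation increases the energy per vertex by a factor of at most $1+9\gamma$, where $\gamma$ is the two-sided expansion of the links (Proposition~\ref{pro:split}). We can therefore repeat it $1/\gamma$ times at a constant price (Proposition~\ref{pro:low}). On the lower half of the levels the negative eigenvalues are automatically small.

On the higher levels the graphs of the links may even be bipartite, and we argue differently. If the inequality fails, then it fails for the top eigenfunction of a certain operator. The eigenvalue equation rules out spikes, and we show that averaging this function gives a counterexample one level down (Proposition~\ref{pro:climb}). This step loses the same factor as~\eqref{eq:AL}, plus a small additive term.

\subsubsection{Small sets and hypercontractivity}
\begin{thm}[Non-expanding sets are local, informal version of Theorems~\ref{thm:sets} and~\ref{thm:hyper}]\label{thm:sets-informal}
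Suppose that $\Pi_k=O(1)$. If the down-up walk leaves $A\subseteq X[k]$ with probability $K/k$, then $99\%$ of $A$ is covered by links of $O(K)$ vertices in which $A$ has density $e^{-O(K)}$. Moreover, the walk which resamples a constant fraction of the vertices is hypercontractive on functions that are not concentrated in links.
\end{thm}

The bounds $O(K)$ and $e^{-O(K)}$ are those of~\cite{KLLM24}, and they cannot be improved even in product spaces. In the appendix we show that for $\lambda$-local spectral expanders the hidden constants must grow exponentially with $\lambda k$. So the first statement holds with dimension-free constants {\em exactly} in the range $\lambda=O(1/k)$.

We prove two further results of this kind. If we only know that the down-up walk in every link has a spectral gap of the optimal order, then the cost of $A$ is still polynomial in $K$ (Theorem~\ref{thm:gap}). For sets of measure about $1/2$, where the cost is always small, we prove an analogue of the KKL theorem: after pinning $O(K)$ vertices, one of them has influence $e^{-O(K)}$ (Theorem~\ref{thm:kkl}).

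\subsubsection{Rapid mixing}
\begin{thm}[From spectral expansion to entropy, informal version of Theorem~\ref{thm:lsi}]\label{thm:lsi-informal}
If every face $T$ lies in a random face of $X[k]$ with probability at least $b^{|T|}$, then the down-up walk satisfies a log-Sobolev inequality with constant $O(\Pi_k\log(1/b))$.
\end{thm}

The factor $\log(1/b)$ is necessary already for the uniform distribution on $\Omega^k$.

\subsubsection{Explicit construction}
\begin{thm}[Explicit construction, informal version of Theorem~\ref{thm:explicit}]\label{thm:explicit-informal}
Theorem~\ref{thm:sets-informal} holds with absolute constants on every level of every Ramanujan complex whose thickness is at least quadratic in its dimension, and on every level of every matroid.
\end{thm}

\subsection{Related work}
Hypercontractivity for global functions on product spaces is due to Keevash, Lifshitz, Long and Minzer~\cite{KLLM24}. Keller, Lifshitz and Marcus~\cite{KLM23} sharpened it, and the discount $r^{-|T|}$ in our pinned mean comes from their notion of globalness. Keevash and Lifshitz~\cite{KL23} treated the symmetric group.

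The closest earlier results are those of~\cite{BHKL22,GLL22} and their strengthening by Hopkins~\cite{Hop25}. They rely on approximate Fourier decompositions, and they require exponentially small eigenvalues together with two-sided expansion or partiteness. Gotlib and Kaufman~\cite{GK23} refine~\eqref{eq:AL} for structured functions, and the goal of a KKL theorem for arbitrary high dimensional expanders is pursued by Hopkins in~\cite{Hop26}. As far as we know, no dimension-free theorem was available under the sole assumption $\lambda=O(1/k)$. Where the earlier theorems apply they give some conclusions that we do not prove here, notably fourth and higher moments and the booster theorem of~\cite{Hop25}.

A second line of work derives entropy decay from local expansion. Cryan, Guo and Mousa~\cite{CGM21} proved a modified log-Sobolev inequality when all the $\lambda_j$ vanish. For $\eta$-spectrally independent distributions~\cite{ALO20} with marginals at least $b$, Chen, Liu and Vigoda~\cite{CLV21} proved that entropy factorizes over random blocks of $s$ out of $n$ coordinates with constant $(2n/s)^{O(\eta/b^2+1)}$. Blanca et al.~\cite{BCC22} replaced $b^2$ by $b$. Theorem~\ref{thm:block} gives $O(\log(2/b))\cdot(2n/s)^{2\eta+1}$. Entropic independence~\cite{AJK22} avoids $b$ altogether, but it assumes spectral independence under all external fields.

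Removing one coordinate at a time while following the Dirichlet form is the martingale method of Lu and Yau~\cite{LY93}. What we add to it is the split into a forgotten part and a pinned part, and the climbing step. The truncated square which defines the split is Huber's loss function from robust statistics.

\subsection{Organization of this paper}
Section~\ref{sec:main} proves Theorem~\ref{thm:main-informal}. Section~\ref{sec:sets} treats small sets, hypercontractivity and influences (Theorem~\ref{thm:sets-informal}). Section~\ref{sec:mixing} treats mixing (Theorem~\ref{thm:lsi-informal}), and Section~\ref{sec:explicit} gives the examples (Theorem~\ref{thm:explicit-informal}). The appendix shows that the range of $\lambda$ is optimal.

\section{Log-Sobolev up to pinning}\label{sec:main}
We prove a slightly stronger form of Theorem~\ref{thm:main-informal}, in which the function inside the logarithm is arbitrary. From now on
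$$C_0=5\cdot10^4\qquad\text{and}\qquad\kappa_k=C_0\Pi_k.$$
Whenever $\kappa_k$ appears we assume that $1\le k\le n$ and that $\lambda_0,\dots,\lambda_{k-2}<1$.

\begin{thm}[Log-Sobolev up to pinning]\label{thm:main}
For every $g:X[k]\to\R$, every non-zero $Z:X[k]\to[0,\infty)$ and every $r\ge e$,
$$\E\left[g^2\log\frac{Z}{M_r(Z)}\right]\le\kappa_k\log r\cdot\Dir_k(g),$$
with the convention $0\log0=0$.
\end{thm}

Section~\ref{sec:defs} defines the split. Section~\ref{sec:props} states three propositions, Section~\ref{sec:proof} deduces the theorem from them, and Section~\ref{sec:proofs} proves them.

\subsection{Definitions}\label{sec:defs}
\begin{dfn}
Write $\Phi(Z)=\log M_e(Z)$. Level $m$ of a complex {\em satisfies $\LS(\kappa)$} if for all functions $g\ge0$ and $Z>0$ on this level,
$$\E[g^2\log Z]\le\kappa\,\Dir_m(g)+\Phi(Z)\norm g^2.$$
\end{dfn}

Level $0$ satisfies $\LS(\kappa)$ for every $\kappa$. For $Z$ on $X[m]$ and a vertex $v$, let $Z^v(y)=Z(y\cup v)$, a function on $X_v[m-1]$. The definition of the pinned mean gives
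\begin{equation}\label{eq:Phi}
\Phi(Z_{m-1})\le\Phi(Z),\qquad \Phi(Z^v)\le\Phi(Z)+1,\qquad \max\log Z\le\Phi(Z)+m.
\end{equation}

\begin{dfn}[Split]
Let $m\ge1$ and $g:X[m]\to[0,\infty)$. For $y\in X[m-1]$, the {\em height} $h(y)$ is the positive solution of
\begin{equation}\label{eq:height}
\E\big[g^2-(g-h(y))_+^2\mid y\big]=h(y)^2,
\end{equation}
or $0$ if $g$ vanishes on all the faces containing $y$. The {\em excess} at a vertex $v$ is the function $p^v(y)=(g(y\cup v)-h(y))_+$ on $X_v[m-1]$.
\end{dfn}

The height is well defined, since~\eqref{eq:height} says that $\E[\omega(g/h(y))\mid y]=1$, where $\omega(t)=t^2-(t-1)_+^2$ increases strictly and continuously from $0$ to $\infty$. Averaging~\eqref{eq:height} shows that the split preserves mass:
\begin{equation}\label{eq:mass}
\norm h^2+\E_v\norm{p^v}^2=\norm g^2.
\end{equation}
Here $v$ is distributed as $v_1$, and norms and Dirichlet forms of $p^v$ are taken in $X_v$.

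We say that $X$ is {\em $\gamma$-two-sided up to level $m$} if, for every face $S$ with $|S|\le m-2$, the walk on the graph of $S$ has norm at most $\gamma$ on functions of mean zero. In this case both $X$ and its vertex links are $\gamma$-two-sided up to level $m-1$.

We also need three known facts.
\begin{lem}\label{lem:facts}
The following hold.
\begin{enumerate}
\item[(a)] All the eigenvalues of the graph of $S$ are at least $-1/(n-|S|-1)$.
\item[(b)] If $\lambda_{j-1},\lambda_j<1$, then $\lambda_{j-1}\le\lambda_j/(1-\lambda_j)$.
\item[(c)] Let $2\le m\le n$ and $G:X[m-1]\to\R$. For $x\in X[m]$ put $UG(x)=\frac1m\sum_{v\in x}G(x\setminus v)$. Then
$$m\big(\norm G^2-\norm{UG}^2\big)\ge(1-\lambda_{m-2})\,\Dir_{m-1}(G).$$
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take an eigenfunction $\varphi$ and expand $\E(\sum_{i>|S|}\varphi(v_i))^2\ge0$, conditioned on $P_{|S|}=S$. Part (b) is Oppenheim's trickling down theorem~\cite{Opp18}. For (c), let $S=P_{m-2}$, $u=v_{m-1}$ and $v=v_m$. Expanding $\norm{UG}^2$, the left hand side equals $(m-1)\E[G(S\cup u)^2-G(S\cup u)G(S\cup v)]$. Given $S$, the expectation is at least $(1-\lambda_{m-2})\Var(G(S\cup u)\mid S)$.
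\end{proof}

\subsection{Main propositions}\label{sec:props}
We start with the effect of the split on the Dirichlet form.

\begin{pro}[The split almost contracts energy]\label{pro:split}
Suppose that $X$ is $\gamma$-two-sided up to level $m\ge1$, where $\gamma\le1/2$. Then the split of any $g:X[m]\to[0,\infty)$ satisfies
$$\Dir_{m-1}(h)+\E_v\,\Dir_{m-1}(p^v)\le(1+9\gamma)\,\frac{m-1}m\,\Dir_m(g).$$
\end{pro}

Repeating the split down to level $0$ gives the inequality on the first $O(1/\gamma)$ levels.

\begin{pro}[Low levels]\label{pro:low}
Under the same assumption, level $m$ satisfies $\LS\big(6(1+9\gamma)^{m-1}\big)$.
\end{pro}

The remaining levels need only one-sided expansion.

\begin{pro}[Climbing one level]\label{pro:climb}
Let $2\le m\le n$ and $\lambda_{m-2}<1$. If level $m-1$ satisfies $\LS(\kappa')$ with $\kappa'\ge4$, then level $m$ satisfies $\LS(\kappa)$ for
$$\kappa=\frac{\kappa'}{1-\lambda_{m-2}}+\frac4m.$$
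\end{pro}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $a$ be the largest integer in $\{1,\dots,\lceil k/2\rceil\}$ such that $\lambda_j\le1/a$ for all $j\le a-2$. If $a\ge2$, then $X$ is $(1/a)$-two-sided up to level $a$, by Lemma~\ref{lem:facts}(a) and $n-a+1\ge a$. If $a=1$, the assumption of Proposition~\ref{pro:low} is vacuous. In both cases level $a$ satisfies $\LS(6e^9)$.

Now apply Proposition~\ref{pro:climb} for $m=a+1,\dots,k$. In step $m$ the ratio between the constant and $\Pi_m$ grows by $4/(m\Pi_m)$. Hence level $k$ satisfies $\LS((6e^9+\Sigma)\Pi_k)$, where
$$\Sigma=\sum_{m=a+1}^k\frac4{m\Pi_m}.$$

We claim that $\Sigma\le8$. This is clear if $a=\lceil k/2\rceil$. Otherwise, by the maximality of $a$, there is $i\le a-1$ with $\lambda_i>1/(a+1)$. Lemma~\ref{lem:facts}(b) says that $\lambda_j\ge\lambda_{j-1}/(1+\lambda_{j-1})$, so by induction $\lambda_j\ge1/(a+1+j)$ for $i\le j\le k-2$. For $a<m\le k$ it follows that
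$$\frac1{\Pi_m}\le\prod_{j=a-1}^{m-2}\frac{a+j}{a+j+1}=\frac{2a-1}{a+m-1}\le\frac{2a}m,$$
and therefore $\Sigma\le8a\sum_{m>a}m^{-2}\le8$.

Since $6e^9+8<C_0$, level $k$ satisfies $\LS(\kappa_k)$. Put $t=\log r\ge1$ and let $Z>0$. By Jensen's inequality, $t\,\Phi(Z^{1/t})\le\log M_r(Z)$. Also $\Dir_k(|g|)\le\Dir_k(g)$. So applying $\LS(\kappa_k)$ to $|g|$ and $Z^{1/t}$ and multiplying by $t$ gives the theorem for $Z>0$. For $Z\ge0$, apply it to $Z+\varepsilon$ and let $\varepsilon\to0$. \qed

\subsection{Proofs of the main propositions}\label{sec:proofs}
We first examine the split over a single face $y\in X[m-1]$. Abbreviate $g=g(y\cup v)$ and $h=h(y)$, and put
$$p=(g-h)_+,\qquad q=(h-g)_+,\qquad \beta=2(g-h)+\frac{q^2}h.$$
When $h=0$ we have $g=p=q=0$, and we set $q^2/h=0$. Checking the cases $g\ge h$ and $g<h$ separately gives
\begin{equation}\label{eq:beta}
g^2-p^2=h^2+h\beta\qquad\text{and}\qquad|\beta|\le2|g-h|.
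\end{equation}

\begin{lem}[The height is close to the mean]\label{lem:fiber}
Condition on $y$, and let $G$ and $s^2$ be the mean and the variance of $g$. Then
$$\E\beta=0,\qquad 0\le h-G\le s/2,\qquad \E p^2\le s^2,\qquad \E\beta^2\le5s^2.$$
\end{lem}
\begin{proof}
We may assume that $h>0$. The first claim follows from~\eqref{eq:height} and~\eqref{eq:beta}. It says that $h-G=\E q^2/(2h)$. Since $0\le q\le h$, we get $0\le h-G\le\E q/2$. In particular $p\le(g-G)_+$, which gives $\E p^2\le s^2$.

We also have $h-G=\E q-\E p$. Together with $h-G\le\E q/2$ this gives $\E q/2\le\E p$, and hence
$$h-G\le\E p\le\E(g-G)_+=\tfrac12\E|g-G|\le s/2.$$
Finally, $\E\beta^2\le4\E(g-h)^2=4s^2+4(h-G)^2\le5s^2$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{pro:split}}
For $m=1$ both sides vanish, so let $m\ge2$. Fix $S\in X[m-2]$ and let $(u,v)$ be a random edge of its graph. We use the notation above with $y=S\cup u$. Thus $g$ is a symmetric function of $(u,v)$, the height $h$ is a function of $u$, and $p,q,\beta$ are functions of the ordered pair. Put
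$$G(u)=\E[g\mid u],\qquad\sigma^2=\E\Var(g\mid u)=\E\Var(g\mid v).$$
By symmetry $\E[g\mid v]=G(v)$. We will prove that
\begin{equation}\label{eq:local}
\Var h+\E\Var(p\mid v)\le(1+9\gamma)\sigma^2.
\end{equation}
Averaging~\eqref{eq:local} over $S$ and multiplying by $m-1$ gives the proposition, because $v_1,\dots,v_m$ are exchangeable.

Define the following functions of $v$:
$$H=\E[h\mid v],\qquad P=\E[p\mid v],\qquad Q=\E[q\mid v].$$
We have $\E h^2+\E p^2=\E g^2$ by~\eqref{eq:height}, and $\sigma^2=\E g^2-\E G(v)^2$. Therefore
\begin{equation}\label{eq:difference}
\Var h+\E\Var(p\mid v)-\sigma^2=\E\big[G(v)^2-P^2\big]-(\E h)^2.
\end{equation}
Since $g=h+p-q$, we have $G(v)=H+P-Q$. By Cauchy--Schwarz, $Q^2\le H\,\E[q^2/h\mid v]$. As $PQ\ge0$, we get
$$G(v)^2-P^2=H^2+2H(P-Q)+Q^2-2PQ\le H^2+H\,\E[\beta\mid v].$$
Now $\E H=\E h$ and $\E\beta=0$, so~\eqref{eq:difference} is at most
\begin{equation}\label{eq:error}
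\Var H+\Cov(H,\beta)\le\gamma^2\Var h+\gamma\sqrt{\Var h}\cdot\sqrt5\,\sigma.
\end{equation}
Here we used Lemma~\ref{lem:fiber}, and the fact that $H$ is obtained from $h$ by one step of the walk on the graph of $S$.

It remains to bound $\Var h$. Both $G(u)$ and $G(v)$ are at $L^2$ distance $\sigma$ from $g$, so
$$\Var G\le2(1-\gamma)\Var G\le\E\big(G(u)-G(v)\big)^2\le4\sigma^2.$$
By Lemma~\ref{lem:fiber}, $\norm{h-G(u)}\le\sigma/2$. Hence $\sqrt{\Var h}\le5\sigma/2$, and~\eqref{eq:error} is at most $(\frac{25}8+\frac52\sqrt5)\gamma\sigma^2\le9\gamma\sigma^2$. This proves~\eqref{eq:local}. \qed

\subsubsection{Proof of Proposition~\ref{pro:low}}
We use induction on $m$, for all complexes at once. Put $\kappa'=6(1+9\gamma)^{m-2}$. Level $m-1$ of $X$ and of every $X_v$ satisfies $\LS(\kappa')$, trivially if $m=1$ and by induction otherwise. Let $g\ge0$ and $Z>0$ be functions on $X[m]$, and put $\sigma^2=\Dir_m(g)/m$.

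Recall that for any probability density $\rho$,
$$\E[\rho\log Z]\le\log\E Z+\E[\rho\log\rho]\le\log\E Z+\E(\rho-1)^2.$$
Condition on a face $y$ with $h(y)>0$ and take $\rho=(g^2-p^2)/h^2=1+\beta/h$. Multiplying by $h^2$, averaging over $y$ and using Lemma~\ref{lem:fiber}, we bound the forgotten part:
\begin{align*}
\E\big[(g^2-p^2)\log Z\big]&\le\E[h^2\log Z_{m-1}]+5\sigma^2\\
&\le\kappa'\Dir_{m-1}(h)+\Phi(Z)\norm h^2+5\sigma^2.
\end{align*}
The second inequality is $\LS(\kappa')$ in $X$, together with~\eqref{eq:Phi}.

For the pinned part we use $\LS(\kappa')$ in each $X_v$, and again~\eqref{eq:Phi}:
$$\E[p^2\log Z]\le\kappa'\,\E_v\,\Dir_{m-1}(p^v)+(\Phi(Z)+1)\,\E_v\norm{p^v}^2.$$
By Lemma~\ref{lem:fiber}, $\E_v\norm{p^v}^2\le\sigma^2$. Adding the two bounds, and using~\eqref{eq:mass} and Proposition~\ref{pro:split}, we get
$$\E[g^2\log Z]-\Phi(Z)\norm g^2\le6\sigma^2+\kappa'(1+9\gamma)(m-1)\sigma^2\le6(1+9\gamma)^{m-1}\Dir_m(g),$$
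as required. \qed

\subsubsection{Proof of Proposition~\ref{pro:climb}}
Suppose that $\LS(\kappa)$ fails on level $m$ for some $Z>0$. Then
$$\Lambda=\max_{\norm g=1}\big(\E[g^2\log Z]-\kappa\,\Dir_m(g)\big)>\Phi(Z).$$
Multiplying $Z$ by a constant shifts both sides equally, so we may assume that $\Lambda=0$ and $\Phi(Z)<0$. By~\eqref{eq:Phi}, $\log Z<m$ everywhere.

Since $\Dir_m(|g|)\le\Dir_m(g)$, the maximum is attained by some $g\ge0$. Put $G=g_{m-1}$ and $F=UG$. The operator $U$ is the adjoint of $g\mapsto g_{m-1}$, so the eigenvalue equation of $g$ is $g\log Z=\kappa m(g-F)$. Equivalently,
$$g=\xi F,\qquad\text{where}\qquad\xi=\Big(1-\frac{\log Z}{\kappa m}\Big)^{-1}\in(0,2).$$
Write $N=\kappa m/2\ge4$, so that $\sqrt Z=\exp(N(1-1/\xi))$. The function $t\mapsto\exp(N(1-1/t))$ is convex on $(0,N/2]$, and in particular on $(0,2)$.

Fix $y\in X[m-1]$ with $G(y)>0$, and abbreviate $G=G(y)$ and $\bar F=\E[F\mid y]$. Since $g\le2F$, we have $\bar F\ge G/2$. Consider the probability density $F/\bar F$ on the faces containing $y$. Under it the mean of $\xi$ is $G/\bar F$. By Jensen's inequality and Cauchy--Schwarz,
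$$\exp\big(N(1-\bar F/G)\big)\le\E\big[\sqrt Z\,F/\bar F\mid y\big]\le Z_{m-1}(y)^{1/2}\Big(1+\frac{\Var(F\mid y)}{\bar F^2}\Big)^{1/2}.$$
Taking logarithms and multiplying by $2G^2$ gives
\begin{equation}\label{eq:climb}
G^2\log Z_{m-1}(y)\ge\kappa m\,(G^2-G\bar F)-4\Var(F\mid y).
\end{equation}
This also holds when $G(y)=0$.

Let $\delta=\norm G^2-\norm F^2$. Since $F(P_m)$ is the conditional expectation of $G(P_{m-1})$ given $P_m$, we have
$$\E[G^2-G\bar F]=\delta\qquad\text{and}\qquad\E\Var(F\mid P_{m-1})\le\E\big(F(P_m)-G(P_{m-1})\big)^2=\delta.$$
Averaging~\eqref{eq:climb} and using Lemma~\ref{lem:facts}(c), we obtain
$$\E[G^2\log Z_{m-1}]\ge(\kappa m-4)\delta\ge\Big(\kappa-\frac4m\Big)(1-\lambda_{m-2})\,\Dir_{m-1}(G)=\kappa'\Dir_{m-1}(G).$$
But $G\ne0$ and $\Phi(Z_{m-1})\le\Phi(Z)<0$, so this contradicts $\LS(\kappa')$ on level $m-1$. \qed

\section{Small sets and hypercontractivity}\label{sec:sets}
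This section derives four theorems from Theorem~\ref{thm:main}. Following~\cite{KM17}, for $A\subseteq X[k]$ let $\psi(A)$ be the set of {\em colorful} faces of $X[k+1]$, those which contain both a face of $A$ and a face of $X[k]\setminus A$.

\begin{thm}[Non-expanding sets are local]\label{thm:sets}
Let $A\subseteq X[k]$ be non-empty, with $\Dir_k(\one_A)\le K\mu(A)$. Then:
\begin{enumerate}
\item[(a)] $\cost(A)\le\kappa_kK$.
\item[(b)] For every $t>0$, all but a $\kappa_kK/t$ fraction of $A$ (in measure) consists of faces which contain some $T$ with $|T|\le t$ and $\mu(A\mid T)\ge e^{-t}$.
\item[(c)] If $k<n$, then $\displaystyle\frac{\mu(\psi(A))}{\mu(A)}\ge\frac{4\cost(A)}{(k+1)\kappa_{k+1}}$.
\end{enumerate}
\end{thm}

Next consider the walk on $X[k]$ which keeps $\ell$ random vertices and resamples all the others. It is the analogue of the noise operator. It acts by $f\mapsto f_\ell$, followed by an averaging which contracts every $L^q$ norm. Started in $A$, it stays in $A$ with probability $\norm{(\one_A)_\ell}^2/\mu(A)$.

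\begin{thm}[Small set expansion and hypercontractivity]\label{thm:hyper}
Let $0\le\ell<k$ and $r\ge e$, and put
$$L=\sum_{m=\ell+1}^k\frac1m\ \ge\ \frac{k-\ell}k,\qquad\theta=\frac L{L+\kappa_k\log r}.$$
\begin{enumerate}
\item[(a)] For all $w:X[k]\to[0,1]$ and $\varphi:X[k]\to\R$ we have $\norm{(\sqrt w\,\varphi)_\ell}^2\le M_r(w)^\theta\norm\varphi^2$. In particular, $\norm{w_\ell}^2\le M_r(w)^\theta\,\E w$.
\item[(b)] For all $f:X[k]\to\R$ we have $\E|f_\ell|^{2+\theta}\le(10/\theta)^3\,M_r(f^2)^{\theta/2}\,\norm f^2$.
\end{enumerate}
\end{thm}

For example, if $\E[f^2\mid T]\le r^{|T|}\norm f^2$ for all $T$, then (b) says that $\norm{f_\ell}_{2+\theta}=O_\theta(\norm f_2)$.

There are complexes whose walks have optimal gaps although $\Pi_k$ grows with $k$. The third theorem covers them as well.

\begin{thm}[Optimal gaps in the links suffice]\label{thm:gap}
Let $R,K\ge1$. Suppose that $\Var f\le R\,\Dir_{k-|S|}(f)$ for every face $S$ with $|S|<k$ and every function $f$ on $X_S[k-|S|]$. Then every non-empty $A\subseteq X[k]$ with $\Dir_k(\one_A)\le K\mu(A)$ satisfies $\cost(A)\le2C_0(8RK)^{2R+1}$.
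\end{thm}

Finally, let $f:X[k]\to\{0,1\}$, and let $v\in T$, where $|T|\le k$. The {\em influence of $v$ given $T$} is
$$\Inf_v(f\mid T)=\E\big[\,|f(x)-f_{k-1}(x\setminus v)|\ \big|\ x\supseteq T\big].$$
It is the probability that resampling $v$ changes the value of $f$ at a random face containing $T$.

\begin{thm}[KKL theorem]\label{thm:kkl}
There is an absolute constant $C$ with the following property. Let $2\le k\le n/2$ and $\lambda_0,\dots,\lambda_{k-2}\le1/k$. Let $f:X[k]\to\{0,1\}$ be non-constant, with $\Dir_k(f)\le K\Var f$. Then there are a face $T$ and $v\in T$ with
$$|T|\le CK\qquad\text{and}\qquad\Inf_v(f\mid T)\ge e^{-CK}.$$
\end{thm}

\noindent\textbf{Proof of Theorem~\ref{thm:sets}.}
Part (a) is Theorem~\ref{thm:main} with $g=Z=\one_A$ and $r=e$.

For (b), call $T$ {\em dense} if $e^{-|T|}\mu(A\mid T)\ge e^{-t}$. A dense face has both of the required properties. Let $A'$ be the set of faces of $A$ which contain no dense face, and put $Z=\one_{A'}+e^{-t}\one_{A\setminus A'}$. If $T$ is dense, then no face of $A'$ contains it, so $\E[Z\mid T]\le e^{-t}$. If $T$ is not dense, then $e^{-|T|}\E[Z\mid T]\le e^{-t}$, because $Z\le\one_A$. Thus $M_e(Z)\le e^{-t}$, and Theorem~\ref{thm:main} with $g=\one_A$ gives $t\mu(A')\le\kappa_kK\mu(A)$.

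For (c), the function $U\one_A$ takes values in $\{0,1\}$ outside $\psi(A)$. Hence
$$\norm{\one_A}^2-\norm{U\one_A}^2=\E\big[U\one_A\,(1-U\one_A)\big]\le\mu(\psi(A))/4.$$
By Lemma~\ref{lem:facts}(c) the left hand side is at least $(1-\lambda_{k-1})\Dir_k(\one_A)/(k+1)$, and by (a) we have $\Dir_k(\one_A)\ge\cost(A)\mu(A)/\kappa_k$. \qed
\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:hyper}.}
For (a), assume that $\norm\varphi=1$. Put $g=\sqrt w\,\varphi$ and $a_m=\norm{g_m}^2$, so that $a_\ell\le\dots\le a_k\le1$. We may assume that $\delta=a_\ell$ is positive. Then
$$\sum_{m=\ell+1}^k\frac1m\cdot\frac{\Dir_m(g_m)}{a_m}=\sum_{m=\ell+1}^k\Big(1-\frac{a_{m-1}}{a_m}\Big)\le\sum_{m=\ell+1}^k\log\frac{a_m}{a_{m-1}}\le\log\frac1\delta.$$
So there is a level $\ell<m\le k$ with $\Dir_m(g_m)/a_m\le\log(1/\delta)/L$.

Take $Z=w_m$, and note that $M_r(Z)\le M_r(w)$. By Cauchy--Schwarz, $g_m^2\le Z\cdot(\varphi^2)_m$. Hence $Z>0$ on the support of $g_m$, and $\E[g_m^2/Z]\le1$ when the sum is taken over this support. Jensen's inequality for the density $g_m^2/a_m$ gives
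$$\frac{\E[g_m^2\log Z]}{a_m}\ge\log a_m\ge\log\delta.$$
Theorem~\ref{thm:main} on level $m$, where $\kappa_m\le\kappa_k$, now yields
$$\log\delta\le\log M_r(w)+\frac{\kappa_k\log r}L\log\frac1\delta.$$
This rearranges to $\delta\le M_r(w)^\theta$. The second claim of (a) is the case $\varphi=\sqrt w$.

For (b), scale $f$ so that $M_r(f^2)=1$, and let $q=2+\theta\le3$. Put $A_0=\{|f|\le1\}$ and $A_i=\{2^{i-1}<|f|\le2^i\}$ for $i\ge1$. Then $M_r(\one_{A_i})\le4^{1-i}$ for all $i\ge0$, so by (a)
$$\E|(f\one_{A_i})_\ell|^q\le2^{i\theta}\,4^{(1-i)\theta}\norm f^2\le4\cdot2^{-i\theta}\norm f^2.$$
By the triangle inequality, $\norm{f_\ell}_q\le2\norm f^{2/q}/(1-2^{-\theta/3})\le(10/\theta)\norm f^{2/q}$. \qed
\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:gap}.}
We first bound the $\lambda_j$, by an observation from~\cite{AJK24}. Let $|S|=j$ and $i=k-j\ge2$. Let $\varphi$ be an eigenfunction of the graph of $S$ with mean $0$, norm $1$ and eigenvalue $\lambda$. The function $x\mapsto\sum_{v\in x}\varphi(v)$ on $X_S[i]$ has variance $i+i(i-1)\lambda$ and Dirichlet form at most $i$. Hence $\lambda_j\le R/(k-j-1)$.

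Let $s=\lfloor k/(4RK)\rfloor$. If $s<2R$, then $\cost(A)\le k\le12R^2K$ and we are done. Otherwise $k/s\le8RK$, and $\lambda_j\le1/2$ for $j\le k-s-2$. Therefore
$$\Pi_{k-s}\le\exp\Big(2R\sum_{i=s+1}^{k-1}\frac1i\Big)\le(8RK)^{2R}.$$
Applying the assumption in the link of $P_{k-2s}$ gives
$$\mu(A)-\norm{(\one_A)_{k-2s}}^2=\E\Var(\one_A\mid P_{k-2s})\le R\,\frac{2s}k\,\Dir_k(\one_A)\le\frac{\mu(A)}2.$$
Now use Theorem~\ref{thm:hyper}(a) between the levels $k-s$ and $k-2s$, with $w=(\one_A)_{k-s}$ and $r=e$. It gives $1/2\le e^{-\theta\cost(A)}$. Here $L\ge s/k\ge1/(8RK)$, so $\cost(A)\le1/\theta\le1+C_0(8RK)^{2R+1}$. \qed
\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:kkl}.}
By Lemma~\ref{lem:facts}(a), $X$ is $(1/k)$-two-sided up to level $k$. For $1\le m\le k$ put
$$\Delta_m(y,v)=f_m(y\cup v)-f_{m-1}(y),\qquad (y,v)=(P_{m-1},v_m).$$
These are martingale differences, so $\Var f=\sum_m\norm{\Delta_m}^2$. Put $\sigma^2=\norm{\Delta_k}^2=\Dir_k(f)/k$. Let $D$ be the contraction which maps a function of $(y,v)$, for each fixed $v$, to its average one level down in $X_v$.

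For $m\ge2$ and $S\in X[m-2]$, with $(u,v)$ a random edge of the graph of $S$,
$$D\Delta_m(S,v)=f_{m-1}(S\cup v)-\E[f_{m-1}(S\cup u)\mid v]=\Delta_{m-1}(S,v)-\E[\Delta_{m-1}(S,u)\mid v].$$
Since $\Delta_{m-1}(S,\cdot)$ has mean zero, it follows that $\norm{\Delta_{m-1}-D\Delta_m}\le\norm{\Delta_{m-1}}/k$.

For $0\le j<k$ write $a_j=\norm{\Delta_{k-j}}$, $b_j=\norm{D^j\Delta_k}$ and $s_j=a_1+\dots+a_j$. Telescoping the last bound gives $a_j\le b_j+s_j/k$. Thus $s_j\le(s_{j-1}+b_j)/(1-1/k)$ for $j\ge1$, and so $s_{k-1}\le e\sum_jb_j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:kkl}
\Var f=\sum_ja_j^2\le2\sum_jb_j^2+\frac{2e^2}k\Big(\sum_jb_j\Big)^2\le17\sum_jb_j^2.
\end{equation}

Let $t$ be the minimum of $|T|+\log(1/\Inf_v(f\mid T))$ over all $T$ and $v\in T$. We have to show that $t\le CK$. Clearly $t\ge1$. By~\eqref{eq:kkl} we have $\sigma>0$, so $f$ is non-constant on the faces containing some $y\in X[k-1]$. Taking $T$ to be one of these faces on which $f$ has its less likely value shows that $t\le k+\log2\le2k$.

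For each $v$, the function $w=|\Delta_k(\cdot,v)|$ on $X_v[k-1]$ has values in $[0,1]$ and satisfies $M_e(w)\le e^{1-t}$. In $X_v$ the constant $\kappa_{k-1}$ is at most $\kappa=eC_0$. Apply Theorem~\ref{thm:hyper}(a) there and average over $v$. Since $f$ is Boolean, $\E|\Delta_k|=2\sigma^2$, and we get
$$b_j^2\le2\sigma^2\exp\Big(-\frac{(t-1)j}{k(\kappa+1)}\Big)\le2e\sigma^2\exp\Big(-\frac{tj}{k(\kappa+1)}\Big).$$
Substituting in~\eqref{eq:kkl} and using $t\le2k$,
$$\Var f\le34e\,\sigma^2\Big(1+\frac{k(\kappa+1)}t\Big)\le34e(\kappa+3)\,\frac{\Dir_k(f)}t.$$
Hence $t\le34e(\kappa+3)K$. \qed

\section{Rapid mixing of high order random walks}\label{sec:mixing}
When no face is too rare, pinning cannot raise a mean by much, and Theorem~\ref{thm:main} becomes a statement about entropy.

\begin{thm}[Log-Sobolev inequality]\label{thm:lsi}
Let $0<b\le1/e$, and suppose that $\Pr[T\subseteq P_k]\ge b^{|T|}$ for all faces $T$ with $|T|\le k$. Then every $f:X[k]\to[0,\infty)$ satisfies
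$$\Ent f\le\kappa_k\log(1/b)\,\Dir_k(\sqrt f)\le k\kappa_k\log(1/b)\,\big(\Ent f-\Ent f_{k-1}\big).$$
In particular, the down-up walk mixes in $O\big(k\,\Pi_k\log(1/b)\log(2k\log(1/b))\big)$ steps from any starting face.
\end{thm}

A complex is {\em $\eta$-spectrally independent} if $\lambda_j\le\eta/(n-j-1)$ for all $j$. For a distribution on $\Omega^n$, the second assumption below holds whenever all of its non-zero conditional marginals are at least $b$.

\begin{thm}[Block factorization of entropy]\label{thm:block}
Suppose that $X$ is $\eta$-spectrally independent and that $\Pr[T\subseteq P_n]\ge b^{|T|}$ for all faces $T$. Then for every integer $s$ with $4\eta+2\le s\le n/2$ and every $f:X[n]\to[0,\infty)$,
$$\Ent f\le2C_0\log(2e/b)\Big(\frac{2n}s\Big)^{2\eta+1}\,\E\Ent(f\mid P_{n-s}).$$
\end{thm}

\noindent\textbf{Proof of Theorem~\ref{thm:lsi}.}
We have $\E[f\mid T]\le\E f/\Pr[T\subseteq P_k]$, so $M_{1/b}(f)=\E f$. The first inequality is now Theorem~\ref{thm:main} with $g=\sqrt f$ and $Z=f$.

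For the second, note that $\Ent f-\Ent f_{k-1}=\E\Ent(f\mid P_{k-1})$, and that $\Ent f\ge\Var\sqrt f$ on any probability space. Indeed, if $\E f=1$, then $\E[f\log f]\ge2\E[f-\sqrt f]\ge1-(\E\sqrt f)^2$.

The operator $U$ does not increase entropy. So each step of the walk multiplies the relative entropy to $\mu$ by at most $1-1/(k\kappa_k\log(1/b))$. Initially the relative entropy is at most $k\log(1/b)$, and Pinsker's inequality gives the mixing time. \qed
\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:block}.}
Consider the levels $n-s<m\le n-s/2$. There are at least $s/3$ of them. For such $m$ and $j\le m-2$ we have $n-j-1\ge s/2+1$. Hence $\lambda_j\le1/2$, and
$$\Pi_m\le\exp\Big(2\sum_{j\le m-2}\lambda_j\Big)\le(2n/s)^{2\eta}.$$
For a face $T$ with $t\le m$ vertices,
$$\Pr[T\subseteq P_m]=\Pr[T\subseteq P_n]\cdot\binom mt\Big/\binom nt\ge\Big(\frac b{2e}\Big)^t.$$
Write $e_m=\Ent f_m$, which is non-decreasing in $m$, and $B=C_0(2n/s)^{2\eta}\log(2e/b)$. Theorem~\ref{thm:lsi} gives $e_{n-s}\le e_m\le nB(e_m-e_{m-1})$. Summing over these levels yields $e_{n-s}\le(3nB/s)(e_n-e_{n-s})$. Thus $e_n\le(4nB/s)(e_n-e_{n-s})$, which is the claim. \qed

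\section{Explicit construction}\label{sec:explicit}
Lubotzky, Samuels and Vishne~\cite{LSV05} constructed explicit infinite families of Ramanujan complexes. These are finite connected complexes covered by the Bruhat--Tits building of $\mathrm{PGL}_n(\F_q((t)))$. Their maximal faces have $n$ vertices, and their degree depends only on $n$ and $q$.

\begin{thm}[Explicit construction]\label{thm:explicit}
Let $X$ be one of the following complexes, with uniform weights:
\begin{itemize}
\item a Ramanujan complex with $n\ge3$ and $q\ge4n^2$;
\item the complex of independent sets of a matroid of rank $n\ge2$.
\end{itemize}
Then $\kappa_k\le eC_0$ for all $k\le n$. Hence Theorems~\ref{thm:main}, \ref{thm:sets} and~\ref{thm:hyper} hold with absolute constants on all levels, and Theorem~\ref{thm:kkl} holds for $2\le k\le n/2$.
\end{thm}

\noindent\textbf{Proof of Theorem~\ref{thm:explicit}.}
It suffices to show that $\lambda_j\le1/n$ for all $j$. For matroids all the $\lambda_j$ vanish, by Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV19}.

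In a Ramanujan complex the graph of every face with at most $n-2$ vertices is connected. The graph of a face with $n-2$ vertices is a complete bipartite graph or the incidence graph of the projective plane over $\F_q$. So $\lambda_{n-2}\le\sqrt q/(q+1)\le1/(2n)$. By Lemma~\ref{lem:facts}(b), $\lambda_j\le1/t$ implies $\lambda_{j-1}\le1/(t-1)$ for $t>1$. Applying this at most $n-2$ times gives $\lambda_j\le1/n$. \qed

\begin{exm}[Permutations]
Let $X$ be the complex of matchings in $K_{n,n}$, and let $k=n-1$. A face of $X[k]$ is a permutation with one position hidden, and on functions of the permutation $\Dir_k$ is a multiple of the Dirichlet form of random transpositions. The graph of a face with $i\ge3$ unmatched positions is $K_i\times K_i$, whose second eigenvalue is $(i-1)^{-2}$. Hence $\Pi_k<2$. So Theorem~\ref{thm:sets} also contains an isoperimetric inequality for the symmetric group, of the kind obtained in~\cite{KL23}.
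\end{exm}

\appendix
\section{The range of $\lambda$ is optimal}
For a $\lambda$-local spectral expander with $\lambda\le1/2$, Theorem~\ref{thm:sets} gives $\cost(A)\le C_0e^{2\lambda k}K$. The next proposition shows that exponential dependence on $\lambda k$ is necessary. In particular, if $\lambda k\to\infty$, then the cost is not bounded even for $K\le1$.

\begin{pro}
Let $0<\lambda<1$ and $\lambda k\ge8$. There are a $\lambda$-local spectral expander $X$ with $n=k$ and a set $A\subseteq X[k]$ such that
$$\Dir_k(\one_A)\le\lambda k\,e^{-\lambda k/8}\mu(A)\qquad\text{and}\qquad\cost(A)\ge\lfloor\lambda k/2\rfloor.$$
\end{pro}
\begin{proof}
Let $m=\lfloor\lambda k/2\rfloor$, and let $q>\max\{k,e^m\}$ be a prime. Choose a uniformly random polynomial $c$ over $\F_q$ of degree less than $m$. Independently for $i=1,\dots,k$, put $x_i=c(i)$ with probability $\lambda$ and $x_i=\bot$ otherwise. Let $X$ be the complex of the distribution of $x$.

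After any pinning, the free coordinates are generated from $c$ by the same rule, and only the law of $c$ changes. For free coordinates $i\ne j$ and any functions $\varphi,\varphi'$,
$$\Cov\big(\varphi(x_i),\varphi'(x_j)\big)=\lambda^2\Cov\big(\varphi(c(i)),\varphi'(c(j))\big),\qquad\Var\varphi(x_i)\ge\lambda\Var\varphi(c(i)).$$
So the correlation between $\varphi(x_i)$ and $\varphi'(x_j)$ is at most $\lambda$. Hence the graph of any face has eigenvalues at most $\lambda$ on the functions which have mean zero on each coordinate. On the orthogonal complement, which consists of the functions of the index $i$ alone, its non-trivial eigenvalues are negative. Thus $X$ is a $\lambda$-local spectral expander.

Let $N$ be the number of coordinates different from $\bot$. If $N\ge m$, then $x$ determines $c$. Put $A=\{x: N\ge m,\ c(0)=0\}$. Fewer than $m$ coordinates carry no information about $c(0)$, so $\mu(A\mid T)\le1/q$ whenever $|T|<m$. Therefore $\cost(A)\ge m$.

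By Chernoff's bound $\Pr[N\le m]\le e^{-\lambda k/8}\le1/2$, so $\mu(A)\ge1/(2q)$. The walk can leave $A$ only if $N=m$ and it deletes one of the $m$ coordinates different from $\bot$. Hence
$$\Dir_k(\one_A)\le\frac{m\Pr[N=m]}q\le\lambda k\,e^{-\lambda k/8}\mu(A),$$
as claimed.
\end{proof}

\end{document}
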